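\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Mad}{\mathbf{Mad}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{lemm}[theo]{\sc Lemma}
\newtheorem{coro}[theo]{\sc Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The logarithmic rate in Cassels' problem]{Multiplicatively badly approximable affine forms and the logarithmic rate in Cassels' problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every $(\alpha,\beta)$, and for all $(\gamma,\delta)$ at once,
\[
\liminf_{q\to\infty}\ q\log q\,\|q\alpha-\gamma\|_\ZZ\,\|q\beta-\delta\|_\ZZ\le C,
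\]
with an absolute constant $C$. The previously known rate was a power of the five times iterated logarithm. For $m$ affine forms in $n$ variables we obtain the rate $(\log q)^{m+n-2}$, and we show that this exponent is best possible. For $n=1$ the same rate holds at almost every point of a self-similar fractal that lies in no hyperplane.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a real $m\times n$ matrix, let $\bb\in\RR^m$, and put $k=m+n$. We write $\|\cdot\|$ for the sup norm and $\|\cdot\|_\ZZ$ for the distance to the nearest integer point. For $\bq\in\ZZ^n$ set
\[
\Pi_+(\bq)=\prod_{j=1}^n\max(1,|q_j|),\qquad
\Pi(A,\bb,\bq)=\Pi_+(\bq)\prod_{i=1}^m\|(A\bq-\bb)_i\|_\ZZ .
\]
For $\lambda\ge0$ we study the sets of \textit{multiplicatively badly approximable} shifts
\[
\Mad_A^\lambda(m,n)=\Big\{\bb\in\RR^m \mid \liminf_{\|\bq\|\to\infty}(\log\|\bq\|)^\lambda\,\Pi(A,\bb,\bq)>0\Big\}.
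\]

If we take $\lambda=0$ and replace $\Pi$ by $\|\bq\|^n\|A\bq-\bb\|_\ZZ^m$, we get the usual badly approximable shifts. These are abundant for every $A$. They have full Hausdorff dimension \cite{BHKV}, and Einsiedler and Tseng \cite{ET} proved that they are winning, even on fractals. See \cite{KKL} for finer results.

As noted in \cite{ET}, products behave quite differently once $k\ge3$. Cassels asked whether there is a pair $(\alpha,\beta)$ such that
\begin{equation}\label{cassels}
\liminf_{|q|\to\infty}|q|\,\|q\alpha-\gamma\|_\ZZ\|q\beta-\delta\|_\ZZ=0\quad\text{for all }\gamma,\delta\in\RR .
\end{equation}
Shapira \cite{Sh} showed that almost every pair has this property; in other words, $\Mad_A^0(2,1)$ is almost surely empty. The basic question is then at which rate badly approximable shifts begin to exist.

Gorodnik and Vishe \cite{GV} proved that, for almost every pair, \eqref{cassels} remains true after inserting a small power of $\log\log\log\log\log|q|$. Both \cite{Sh} and \cite{GV} work near compact orbits of the diagonal group and use the rigidity of commuting toral automorphisms. Rates close to $\log q$ have been obtained when one of the two shifts is fixed in advance, so that the null set of excluded $\beta$ depends on $\gamma$; see Haynes, Jensen and Kristensen \cite{HJK} and Chow and Technau \cite{CT}. To our knowledge, \cite{GV} is the best earlier result that holds for all shifts at once.

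In this paper we determine the critical power of the logarithm for all $m$ and $n$.

\subsection{Statement of results}

We assume $k\ge3$ throughout. Let $X$ be the space of unimodular lattices in $\RR^k$, with its invariant probability measure $m_X$. Put
\[
\Lambda_A=\{(A\bq+\bp,\bq)\mid \bp\in\ZZ^m,\ \bq\in\ZZ^n\},\qquad g_\tau=\diag(e^{\tau/m}I_m,e^{-\tau/n}I_n).
\]
Call a probability measure $\mu$ on the $m\times n$ matrices \textit{effectively equidistributing} if there are $\eta>0$ and $r\ge0$ such that
\begin{equation}\label{equi}
\int f(g_\tau\Lambda_A)\,d\mu(A)=\int f\,dm_X+O\big(e^{-\eta\tau}\|f\|_{C^r}\big)
\end{equation}
for all $f\in C_c^\infty(X)$ and $\tau\ge0$. Here $\|f\|_{C^r}$ is the largest sup norm of a Lie derivative of $f$ of order at most $r$. Measures with a smooth compactly supported density satisfy \eqref{equi}, by Kleinbock and Margulis \cite{KM}. For $n=1$, so does every self-similar measure that is defined by finitely many contracting similarities and is not supported on an affine hyperplane, by B\'enard, He and Zhang \cite{BHZ}. Thus our first result applies to Lebesgue almost every matrix, and also to almost every point in the square of the middle-third Cantor set.

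\begin{theo}\label{thmMain}
Let $\mu$ be effectively equidistributing. There is a constant $C$ with the following property. For $\mu$-almost every $A$ there is $Q_0(A)$ such that, for all $Q\ge Q_0(A)$ and all $\bb\in\RR^m$, some $\bq\in\ZZ^n$ satisfies
\[
\sqrt Q\le q_1,\dots,q_n\le Q\qquad\text{and}\qquad \Pi(A,\bb,\bq)\le\frac{C}{(\log Q)^{k-2}} .
\]
\end{theo}

Our second result shows that the rate is optimal up to a factor $\log\log Q$.

\begin{theo}\label{thmSharp}
For Lebesgue almost every $A$, the set of $\bb\in\RR^m$ with
\[
\liminf_{\|\bq\|\to\infty}\ (\log\|\bq\|)^{k-2}\,(\log\log\|\bq\|)\ \Pi(A,\bb,\bq)>0
\]
has Hausdorff dimension $m$.
\end{theo}

\begin{coro}
For Lebesgue almost every $A$, the set $\Mad_A^\lambda(m,n)$ is empty for $\lambda<m+n-2$ and has full Hausdorff dimension for $\lambda>m+n-2$.
\end{coro}

Theorem~\ref{thmMain} comes from a statement about lattices, in which the products approximate every value in $[-1,1]$ at the same rate. For $v\in\RR^k$ let $\Nm(v)=v_1\cdots v_k$, and put
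\[
\mathcal Q(T)=\{v\in\RR^k\mid e^{-T}<|v_1|,v_2,\dots,v_k<e^T\}.
\]
Let $\mathcal G(T,C)$ be the set of $x\in X$ such that, for every translate $y$ of $x$ and every $\xi\in[-1,1]$, some $v\in y\cap\mathcal Q(T)$ satisfies $|\Nm(v)-\xi|<CT^{2-k}$. This set is open.

\begin{theo}\label{thmLattice}
There is $C=C(k)$ such that $m_X(\mathcal G(T,C))\ge1-T^{-2}$ for all large $T$.
\end{theo}

The exponent has a simple explanation. The region in which we seek $v$ has volume of order $CT$, so a given translate should miss it with probability $e^{-cCT}$. On the other hand, $e^{O(T)}$ translates can be told apart inside $\mathcal Q(T)$. We prove such a probability bound only with a small constant in the exponent, which is too weak for a union bound. We therefore collect the small gain at many successive scales.

Several ideas are borrowed. The use of commutators of root subgroups is inspired by the high entropy method of Einsiedler and Katok \cite{EK}. We make it quantitative with Kaufman's $L^2$ argument for projections \cite{Ka}. The passage through successive scales is an entropy decrement argument in the sense of Tao \cite{Ta}. Lemma~\ref{lemBase} is an overlap estimate of a classical type, compare \cite{Sc}. Theorem~\ref{thmSharp} uses the method of Peres and Schlag \cite{PS}, which Bugeaud and Moshchevitin \cite{BM} applied to Littlewood-type problems. The same factor $\log\log$ appears in Badziahin's theorem \cite{Ba} on homogeneous approximation.

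Section~\ref{secBack} fixes notation. Theorems~\ref{thmLattice}, \ref{thmMain} and~\ref{thmSharp} are proved in Sections~\ref{secLattice}, \ref{secMain} and~\ref{secSharp}, respectively.

\section{Background}\label{secBack}

Lebesgue measure is denoted by $|\cdot|$. Implied constants depend only on $k$, unless other data have been fixed. We use the standard properties of the Shannon entropy $H(\cdot\mid\cdot)$ of random variables with finitely many values.

\subsection{The space of affine lattices}

Let $Y$ be the space of translates of lattices in $X$, and let $\pi:Y\to X$ be the projection. We give $Y$ the metric induced by a right invariant Riemannian metric on $\mathrm{SL}_k(\RR)\ltimes\RR^k$. Let $\lambda_1(x)$ be the length of a shortest nonzero vector of $x$, and put $\lambda_1(y)=\lambda_1(\pi y)$. We need two standard facts, valid for $0<\delta\le1$.

\medskip
\noindent$\bullet$ By Siegel's formula, $m_X\{\lambda_1<\delta\}\ll\delta^k$.

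\noindent$\bullet$ Let $\lambda_1(x)\ge\delta$. Then $x$ has $O((r/\delta)^k)$ nonzero vectors of length at most $r$. By Minkowski's theorems, $x$ has a fundamental parallelepiped of diameter $O(\delta^{1-k})$, and $\|z\wedge z'\|\gg\delta^2$ for linearly independent $z,z'\in x$.
\medskip

For $\bt\in\RR^k$ with $\sum t_i=0$ we write $a_\bt=\diag(e^{t_1},\dots,e^{t_k})$; the letter $\bt$ always denotes such a vector. The matrix units are $E_{ij}$. Let $U$ be the group of upper triangular unipotent matrices, $m_U$ its Haar measure, and $U_1$ the set of its elements with entries in $[-1,1]$.

\subsection{Thin sets and sparse sets}

In this subsection all sets are Borel and depend on a large parameter $R$. A set $\mathcal T\subset Y$ is \textit{thin} if there is $c>0$ such that, for all large $R$,
\[
m_U\{u\in U_1\mid uy\in\mathcal T\}\le e^{-cR}\qquad\text{for every }y\in Y.
\]
When sets depend on further indices, the constants are required to be uniform in these. A union of $R^{O(1)}$ thin sets is then thin.

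By a \textit{row group} we mean a group $W\cong\RR^r$ of matrices $w(\omega)=1+\sum_j\omega_jE_{ij}$, where $i$ is fixed and $j$ runs over $r$ indices greater than $i$.

\begin{lemm}\label{lemThin}
\textup{(a)} If $\mathcal T$ is thin and $t_1\ge\dots\ge t_k$, then $a_\bt^{-1}\mathcal T$ is thin.

\textup{(b)} Let $\mathcal T$ be thin, let $u(\alpha)=1+\alpha E_{ij}\in U$, and let $1\le L\le R^{O(1)}$. The set of $y$ such that $u(\alpha)y\in\mathcal T$ for a proportion more than $R^{-k}$ of the $\alpha\in[-L,L]$ is thin.

\textup{(c)} Let $W$ be a row group. If $|\{\omega\in[-1,1]^r\mid w(\omega)y\in\mathcal T\}|\le e^{-cR}$ for every $y$, then $\mathcal T$ is thin.
\end{lemm}

\begin{proof}
For (a), the set $U'=a_\bt U_1a_\bt^{-1}$ contains $U_1$. A maximal separated subset of $U'$ shows that it is covered by $O(m_U(U'))$ right translates of $U_1$. For (b), cover each $u(\alpha)U_1$ by $R^{O(1)}$ right translates of $U_1$, and use Fubini's theorem and Markov's inequality. Part (c) follows from Fubini's theorem and the invariance of $m_U$.
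\end{proof}

Let $\Theta\ge2$ be an integer, also depending on $R$. A set $\mathcal F\subset Y$ is \textit{sparse along $W$} if there are $c>0$, independent of $R$, and $L\in[1,\Theta]$ with the following property. For each $y\in\mathcal F$, the points of $[-L,L]^r$ within distance $L/\Theta$ of $\{\omega\mid w(\omega)y\in\mathcal F\}$ form a set of measure at most $R^{-c}L^r$.

\begin{lemm}\label{lemSparse}
Suppose that $hw(\omega)h^{-1}=w(\Theta\omega)$ and $N\gg R/\log R$. Let $\mathcal F_1,\dots,\mathcal F_N$ be sparse along $W$, with the same $c$ and $L$. Then the set of $y$ such that $h^ly\in\mathcal F_l$ for at least $N/8$ values of $l$ is thin.
\end{lemm}

\begin{proof}
Fix $y$ and let $F_l=\{\omega\mid h^lw(\omega)y\in\mathcal F_l\}$. Let $\mathcal D_l$ be the standard partition of $\RR^r$ into cubes of side $L\Theta^{-l}$. These partitions are nested. If a cube of $\mathcal D_l$ contains a point $\omega_0\in F_l$, we apply sparseness at $h^lw(\omega_0)y$. It shows that $F_l$ meets at most a proportion $R^{-c}$ of its subcubes from $\mathcal D_{l+1}$. Hence any $j$ of the sets $F_l$ have a common part of measure $O(R^{-cj})$ in $[-1,1]^r$. Since $2^NR^{-cN/8}\le e^{-c'R}$ for some $c'>0$, Lemma~\ref{lemThin}(c) applies.
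\end{proof}

\section{Proof of Theorem~\ref{thmLattice}}\label{secLattice}

Let $R$ be large, put $\epsilon=R^{2-k}$, and let $I\subset[-1,1]$ be an interval of length $\epsilon$. Let $\mathcal S(R,I)$ be the set of $y\in Y$ such that
\begin{itemize}
\item $\lambda_1(a_\bt y)\ge R^{-3}$ whenever $\|\bt\|\le R$, and
\item no $v\in y\cap\mathcal Q(R)$ has $\Nm(v)\in I$.
\end{itemize}

\begin{prop}\label{propThin}
The set $\mathcal S(R,I)$ is thin, uniformly in $I$.
\end{prop}

In Section~\ref{subBase} we consider one target, in which the coordinates vary only by powers of $R$. We show that it is hit with the expected frequency along a root subgroup. In Section~\ref{subMany} we place about $R/\log R$ copies of it along a direction that commutes with a second root subgroup. Along that subgroup the copies act like independent events. After $k-2$ such steps we have a target that is hit almost always, and the proposition follows. In Section~\ref{subAll} we pass from one translate to all translates.

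\subsection{A single target}\label{subBase}

Choose a closed interval $I_0$ of length $\epsilon/8$, at distance at least $\epsilon/4$ from $0$, whose $\epsilon/16$-neighborhood lies in $I$. Put
\[
P=R^{1/(10k)},\qquad V=\epsilon(\log R)^{k-1},
\]
\[
\mathcal R=\{v\in\RR^k\mid 1\le v_2,\dots,v_k\le P,\ \Nm(v)\in I_0\}.
\]
Let $M$ be a large fixed power of $R$. Set $h_0=\diag(M^{k-1},M^{-1},\dots,M^{-1})$ and $L_1=M^k$. Define $\phi_1:Y\to[0,1]$ by
\[
\phi_1(y)=\max\Big\{0,\ \ 1-R^{2k}\min_{v\in y}\dist(v,\mathcal R),\ \ \min\big(1,\,2-2R^3\lambda_1(h_0^{-1}y)\big)\Big\}.
\]
Thus $\phi_1(y)=1$ if $y$ meets $\mathcal R$ or if $\lambda_1(h_0^{-1}y)\le R^{-3}/2$. Directly from the definitions,
\begin{gather}
|\phi_1(gy)-\phi_1(y)|\le R^{O(1)}\|g-1\|\qquad(g\in\mathrm{SL}_k(\RR)),\label{lip1}\\
\phi_1(a_\bt y)=0\qquad(y\in\mathcal S(R,I),\ \|\bt\|\le R/2).\label{vanish}
\end{gather}
For $1\le i<k$ let $u_i(\alpha)=1+\alpha E_{ik}$. Given a function $\phi_i$ and a length $L_i$, we write
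\[
\bar\phi_i(y)=\frac1{2L_i}\int_{-L_i}^{L_i}\phi_i(u_i(\alpha)y)\,d\alpha .
\]
In this subsection we write vectors as $(p,q)$, with $p\in\RR$ and $q=(q_2,\dots,q_k)$. We use the full first row group, $w(\omega)(p,q)=(p+\omega\cdot q,q)$.

\begin{lemm}\label{lemBase}
If $M$ is a sufficiently large power of $R$, there is $c_1\in(0,1)$ such that for every $y\in Y$,
\[
\big|\{\omega\in[-1,1]^{k-1}\mid\bar\phi_1(h_0w(\omega)y)<2c_1V\}\big|\le R^{-1/2}.
\]
\end{lemm}

\begin{proof}
The value $\bar\phi_1(h_0w(\omega)y)$ is the average of $\phi_1(h_0w(\omega')y)$ over $\omega'$ in the segment $S_\omega=\{\omega+\alpha\mathbf e_k\mid|\alpha|\le1\}$. If $\lambda_1(y)<R^{-4}$, this average is $1$. So we assume $\lambda_1(y)\ge R^{-4}$. Then $x=\pi y$ has a fundamental parallelepiped of diameter at most $R^{4k}$. In this proof, the exponents in $R^{O(1)}$ do not depend on $M$.

For $v=(p,q)\in y$ with $q\in[M,MP]^{k-1}$, consider the strip
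\[
F_v=\{\omega\mid h_0w(\omega)v\in\mathcal R\}=\{\omega\mid(p+\omega\cdot q)\,q_2\cdots q_k\in I_0\}.
\]
We use only those $v$ for which $F_v$ meets $[-2,2]^{k-1}$. They satisfy $M\le\|v\|\ll MP$, so there are $O((MP)^k)$ of them. Let $\mathcal N=\sum_v1_{F_v}$. By the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{moments}
\int_{S_\omega}\mathcal N\asymp V,\qquad \sum_{v\ne v'}|F_v\cap F_{v'}\cap S_\omega|\ll V
\end{equation}
for all $\omega\in[-1,1]^{k-1}$ outside a set of measure $R^{-1/2}$.

Each line in direction $\mathbf e_k$ meets $F_v$ in an interval of length
\[
\ell(v)=|I_0|/(q_2\cdots q_{k-1}q_k^2).
\]
On the line through $\omega$, this interval lies in $S_\omega$ if $|p+\omega\cdot q|\le q_k/2$, and misses $S_\omega$ if $|p+\omega\cdot q|>q_k+1$. As $M$ is much larger than $R^{4k}$, we may compare sums over $y$ with integrals. This gives $\int_{S_\omega}\mathcal N\asymp\epsilon(\log P)^{k-1}\asymp V$. For the second estimate we distinguish two kinds of pairs.

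\medskip
\noindent\textit{Pairs with $\|v\wedge v'\|>R^{-9}$.} Suppose that $D<\|v\wedge v'\|\le2D$, where $R^{-9}\le D\ll(MP)^2$, and that $F_v\cap F_{v'}$ contains a point $\omega'\in[-2,2]^{k-1}$. The first coordinates of $w(\omega')v$ and $w(\omega')v'$ are at most $M^{1-k}$ in size. Hence $D\ll\|q\wedge q'\|+PM^{2-k}$, and so $\|q\wedge q'\|\gg D$. It follows that
\begin{equation}\label{overlap}
|F_v\cap F_{v'}\cap[-2,2]^{k-1}|\ll\epsilon^2M^{2-2k}/D .
\end{equation}

First let $D\ge M^{1/2}$. Given $v$, the point $v'$ lies within $O(D/M)$ of the line $\RR v$. This leaves $O(MP(R^{4k}+D/M)^{k-1})$ choices. So the sum of \eqref{overlap} over these pairs is
\[
\ll R^{O(1)}/D+\epsilon^2P^{k+1}(D/M^2)^{k-2}.
\]

Now let $D<M^{1/2}$. The difference $v'-v$ is a multiple of a primitive $z\in x$, and $\|v\wedge z\|\le2D$. For fixed $z$, the line $v+\RR z$ is determined by the element $v\wedge z$ of the $(k-1)$-dimensional space $\RR^k\wedge z$. Different lines give elements at distance $\gg R^{-8}$. So there are at most $R^{O(1)}(1+D)^{k-1}$ lines for each $z$. Each line carries $O((MP/\|z\|)^2)$ pairs, and
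\[
\sum_{0<\|z\|\ll MP}(MP/\|z\|)^2\le R^{O(1)}M^k .
\]
The sum of \eqref{overlap} over these pairs is therefore at most
\[
R^{O(1)}M^{2-k}(1+D)^{k-1}/D\le R^{O(1)}M^{-1/2}.
\]

Summing over dyadic $D$ gives a total of at most $\epsilon^2P^{3k}+R^{O(1)}M^{-1/3}$. This is at most $\epsilon R^{-2/3}$, because $\epsilon\le1/R$. By Fubini's theorem and Markov's inequality, pairs of the first kind contribute at most $\epsilon$ to \eqref{moments}, for all $\omega$ outside a set of measure $R^{-1/2}$.

\medskip
\noindent\textit{Pairs with $\|v\wedge v'\|\le R^{-9}$.} With $z$ as above, there is now at most one line for each $z$, and it passes within $O(R^{-5})$ of the origin. After choosing the sign of $z$ and the order of the pair, we have
\[
v=\tau z+O(R^{-5}),\qquad v'=\tau'z+O(R^{-5}),\qquad 0<\tau<\tau',\quad\tau'-\tau\in\ZZ,
\]
where $\tau z$ and $\tau'z$ are the orthogonal projections of $v$ and $v'$ to $\RR z$. Put $j=\lfloor\tau'\rfloor\ge1$. Then $(z,j)$ determines $v'$ and leaves at most $j$ choices for $v$. Since $1/2<j/\tau'\le1$, we have $\ell(v')\ll\ell(jz)$. Moreover, if $F_{v'}$ meets $S_\omega$, then $jz$ lies in
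\[
\mathcal K=\{(p,q)\mid q\in[M/3,2MP]^{k-1},\ |p+\omega\cdot q|\le2q_k\}.
\]
So these pairs contribute $\ll\sum_{j\ge1}j\sum_{v''\in jx\cap\mathcal K}\ell(v'')$ to \eqref{moments}. For $j\le M^{1/2}$, comparison with an integral bounds the inner sum by $O(j^{-k}V)$. For larger $j$, the inner sum has $O((R^4MP/j)^k)$ terms, each of size $O(M^{-k})$. As $k\ge3$, the total is $\ll V+R^{O(1)}M^{-1/2}\ll V$ for every $\omega$.
\end{proof}

\subsection{Many targets: proof of Proposition~\ref{propThin}}\label{subMany}

Fix $M$ as in Lemma~\ref{lemBase}. Let $B\ge k$ be a constant such that the factor $R^{O(1)}$ in \eqref{lip1} is at most $R^{B-k}$. Put
\[
L_{i+1}=R^{B+8k}L_i,\qquad\Theta=\lceil R^{B+3k}L_{k-1}^2\rceil,\qquad N=\Big\lfloor\frac R{2k\log\Theta}\Big\rfloor\asymp\frac R{\log R}.
\]
For $1\le i<k$ let $h_i=\Theta^{-i/k}\diag(\Theta I_i,I_{k-i})$. Put $V_1=c_1V$, and for $1\le i\le k-2$ define
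\[
\phi_{i+1}(y)=1-\prod_{l=1}^N\big(1-\phi_i(h_i^ly)\big),\qquad V_{i+1}=NV_i/8 .
\]
For $i\le k-2$ we have
\begin{equation}\label{sizes}
NV_i\asymp R^{\,i+2-k}(\log R)^{k-1-i}\qquad\text{and}\qquad NV_i\le\log R.
\end{equation}
Let $G_i\cong\mathrm{SL}_{k-i+1}(\RR)$ be the subgroup acting on the coordinates $i,\dots,k$. It commutes with $h_1,\dots,h_{i-1}$. So \eqref{lip1} gives
\begin{equation}\label{lip}
|\phi_i(gy)-\phi_i(y)|\le R^B\|g-1\|\qquad(g\in G_i).
\end{equation}

Let $\mathcal B_i$ be the set of $y$ such that $\bar\phi_i(h_i^ly)<V_i$ for more than $N/2$ of the indices $1\le l\le N$. By Lemma~\ref{lemBase} and \eqref{lip}, the set $\{\bar\phi_1<V_1\}$ is sparse along the full first row group, with $L=L_1$. Hence $\mathcal B_1$ is thin by Lemma~\ref{lemSparse}. The next lemma is the inductive step.

\begin{lemm}\label{lemStep}
Let $1\le i\le k-2$, and suppose that $\mathcal B_i$ is thin. Then, outside a thin set,
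\begin{equation}\label{step}
1-\bar\phi_{i+1}\le R^{-k}+(1+V_i)^{-N/4}.
\end{equation}
\end{lemm}

\begin{proof}
Write $h=h_i$, $u=u_{i+1}$ and $L=L_{i+1}$. Let $W\subset G_i$ be the row group of matrices $w(s,\beta)=1+sE_{i,i+1}+\beta E_{ik}$. The element $h$ commutes with $u$ and expands $W$ by $\Theta$. Also $w(0,\beta)=u_i(\beta)$, and
\begin{equation}\label{heis}
u(\alpha)\,w(s,\beta)=w(s,\beta-s\alpha)\,u(\alpha).
\end{equation}
Let $\psi=\min(\bar\phi_i,V_i)$. Since $W$ is abelian, $\bar\phi_i$ and $\psi$ satisfy \eqref{lip} for $g\in W$. Define
\begin{align*}
\Phi_l(y)&=\prod_{j=1}^l(1-\phi_i+\psi)(h^jy),\qquad Z_l(y)=\frac1{2L}\int_{-L}^L\Phi_l(u(\alpha)y)\,d\alpha,\\
D_l(y)&=\frac1{2L}\int_{-L}^L\Phi_{l-1}\big(h^{-l}u(\alpha)y\big)\,(\bar\phi_i-\phi_i)(u(\alpha)y)\,d\alpha .
\end{align*}
By \eqref{sizes} we have $0\le\Phi_l\le(1+V_i)^N\le R$ for $l\le N$. Moreover $Z_0=1$, and
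\begin{equation}\label{twobounds}
Z_l(y)\le(1+V_i)Z_{l-1}(y),\qquad Z_l(y)\le Z_{l-1}(y)+D_l(h^ly).
\end{equation}

We claim that $\mathcal F_l=\{|D_l|>R^{-k}\}$ is sparse along $W$. Fix any $y$, and put
\[
\varrho(\alpha)=\Phi_{l-1}(h^{-l}u(\alpha)y),\qquad F(\alpha,\beta)=\varrho(\alpha)\,\phi_i\big(u_i(\beta)u(\alpha)y\big)
\]
for $|\alpha|\le L$ and $|\beta|\le3L$. Let $F=0$ elsewhere. Let $\bar F(\alpha,\beta)$ be the average of $F(\alpha,\cdot)$ over $[\beta-L_i,\beta+L_i]$, and put $f=\bar F-F$.

Let $|s|\le\sigma:=R^{-B-3k}$ and $|\beta|\le L$. We use \eqref{heis} in the definition of $D_l(w(s,\beta)y)$. The first factor involves only the elements $h^{j-l}$ with $j<l$, and these contract $W$ by at least $\Theta$. So that factor is $\varrho(\alpha)+O(R^{B+2}L/\Theta)$. In the second factor we may drop $w(s,0)$ at a cost of $O(R^B\sigma)$. Hence
\[
D_l(w(s,\beta)y)=\frac1{2L}\int f(\alpha,\beta-s\alpha)\,d\alpha+O(R^{-2k}).
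\]
The Fourier transform of the last integral in the variable $\beta$ is $\hat f(s\zeta,\zeta)$. Also $|\hat f(\eta,\zeta)|\ll\min(1,L_i|\zeta|)\,|\hat F(\eta,\zeta)|$. By Plancherel's theorem,
\[
\iint\Big|\int f(\alpha,\beta-s\alpha)\,d\alpha\Big|^2d\beta\,ds=\iint\frac{|\hat f(\eta,\zeta)|^2}{|\zeta|}\,d\eta\,d\zeta\ll L_i\|F\|_2^2\ll L_iR^2L^2 .
\]
So the mean of $D_l(w(s,\beta)y)^2$ over $[-\sigma,\sigma]\times[-L,L]$ is
\[
\ll R^2L_i/(\sigma L)+R^{-4k}\ll R^{-4k}.
\]
Since $y$ was arbitrary, the same bound holds for the mean over $[-L,L]^2$. By \eqref{heis} and \eqref{lip}, moving $(s,\beta)$ by $L/\Theta$ changes $D_l(w(s,\beta)y)$ by $O(R^{B+2}L^2/\Theta)=O(R^{-2k})$. The claim now follows from Chebyshev's inequality.

By Lemmas~\ref{lemSparse} and~\ref{lemThin}(b), every $y$ outside a thin set has two properties. First, $h^ly\in\mathcal F_l$ for fewer than $N/8$ values of $l$. Second, $u(\alpha)y\in\mathcal B_i$ for at most a proportion $R^{-k}$ of the $\alpha\in[-L,L]$. The first property and \eqref{twobounds} give
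\[
Z_N(y)\le(1+V_i)^{N/8}(1+NR^{-k})\le(1+V_i)^{N/4}.
\]
On the other hand, $1-\phi_i+\psi\ge(1-\phi_i)(1+\psi)$. So outside $\mathcal B_i$ we have
\[
\Phi_N\ge(1-\phi_{i+1})(1+V_i)^{N/2}.
\]
Averaging over $\alpha$ and using the second property proves \eqref{step}.
\end{proof}

If $i<k-2$, then $NV_i\to0$ and $R^{-k}=o(NV_i)$ by \eqref{sizes}. So \eqref{step} shows that $\{\bar\phi_{i+1}<V_{i+1}\}$ is thin, and then $\mathcal B_{i+1}$ is thin by Lemma~\ref{lemThin}(a). By induction, \eqref{step} holds outside a thin set for $i=k-2$. Here $V_{k-2}\to0$ and $NV_{k-2}\asymp\log R$. We obtain $c>0$ such that
\[
\mathcal T=\{1-\bar\phi_{k-1}>R^{-c}\}
\]
is thin.

The set $\mathcal F=\{\phi_{k-1}=0\}\setminus\mathcal T$ is sparse along $u_{k-1}(\RR)$, with $L=L_{k-1}$. Indeed, by \eqref{lip} we have $\phi_{k-1}\le1/2$ on the set that appears in the definition of sparseness. So this set has measure at most $4LR^{-c}$.

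Finally, if $1\le l_1,\dots,l_{k-1}\le N$, then $h_1^{l_1}\cdots h_{k-1}^{l_{k-1}}=a_\bt$ with $\|\bt\|\le R/2$. By \eqref{vanish}, every $y\in\mathcal S(R,I)$ satisfies $\phi_{k-1}(h_{k-1}^ly)=0$ for $1\le l\le N$. So either $h_{k-1}^ly\in\mathcal T$ for some $l$, or $h_{k-1}^ly\in\mathcal F$ for all $l$. Both conditions define thin sets, by Lemmas~\ref{lemThin}(a) and~\ref{lemSparse}. This proves Proposition~\ref{propThin}. \qed

\subsection{All translates at once}\label{subAll}

We now allow the translate to depend on the lattice in an arbitrary way. If it lands in a set that is exponentially small along a root subgroup, then it carries information about the position of the lattice along that subgroup. The next lemma shows that it cannot carry such information at many scales.

Let $J\ge2$ be an integer, and put $R_j=J^{j-J-1}T$ for $0\le j\le J$. Divide $[0,R_J]$ into closed intervals of length $R_j$, called the \textit{intervals of level $j$}. Given a root subgroup $u(\alpha)=1+\alpha E_{pq}$, let $d_s=a_{s\bt}$, where $t_p=t_q=10k(k-2)$ and all other $t_i$ equal $-20k$. Then $d_s$ commutes with $u$, and $|t_i|\ge10k$ for all $i$.

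\begin{lemm}\label{lemEntropy}
For each $c>0$ there is $C_1=C_1(k,c)$ such that the following holds for every $J$, once $T$ is large in terms of $J$. Let $\mathcal X\subset X$ be a Borel set with $m_X(\mathcal X)\ge T^{-k-1}$, such that $\lambda_1(d_sx)\ge T^{-2}$ for $x\in\mathcal X$ and $0\le s\le R_J$. Let $y:\mathcal X\to Y$ be a Borel section of $\pi$. Let $\mathcal E_1,\dots,\mathcal E_J\subset Y$ be Borel sets such that, for all $y'\in Y$,
\begin{equation}\label{rootthin}
\big|\{\alpha\in[0,1]\mid\dist(u(\alpha)y',\mathcal E_j)\le e^{-4kR_j}\}\big|\le e^{-cR_j}.
\end{equation}
Choose $x$ uniformly from $\mathcal X$, and independently choose $s$ uniformly from the midpoints of the intervals of level $j$. Let $p_j$ be the probability that $d_sy(x)\in\mathcal E_j$. Then $p_1+\dots+p_J\le C_1$.
\end{lemm}

\begin{proof}
Choose $(x_0,\alpha)\in X\times[0,1)$ from the product measure, conditioned on $u(\alpha)x_0\in\mathcal X$. Then $x=u(\alpha)x_0$ is uniform in $\mathcal X$. Until the last step we fix $x_0$. Then $\alpha$ is uniform on a set of some measure $e^{-\kappa}$, and $\lambda_1(d_sx_0)\ge T^{-2}/2$ for $0\le s\le R_J$. We regard $z=u(-\alpha)y(x)$ as a random point of the torus $\pi^{-1}(x_0)=\RR^k/x_0$.

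For an interval $\Delta$ of any level, give this torus the metric induced by the norm $\|v\|_\Delta=\max_{s\in\Delta}\|d_sv\|$. Partition it into the Voronoi cells of a maximal $\frac12T^{-3}$-separated set. The cells have diameter at most $T^{-3}$, a ball of radius $T^{-3}$ meets $O(1)$ of them, and their number is at most $T^{O(1)}e^{O(|\Delta|)}$. Let $\zeta_\Delta$ be the cell containing $z$.

Let $\Delta$ have level $j\ge1$, and let $\Delta'$ run over its subintervals of level $j-1$. Suppose that two points share a cell for every $\Delta'$. Then their difference has lifts $v_{\Delta'}\in\RR^k$ with $\|v_{\Delta'}\|_{\Delta'}\le T^{-3}$. The lifts for adjacent intervals coincide, since $\lambda_1(d_sx_0)>2T^{-3}$ at the common endpoint $s$. So the two points are within $T^{-3}$ in the metric for $\Delta$. Hence
\begin{equation}\label{glue}
H\big(\zeta_\Delta\mid(\zeta_{\Delta'})_{\Delta'}\big)=O(1).
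\end{equation}

Divide $[0,1)$ into $n_j=\lceil e^{5kR_j}\rceil$ equal intervals, and let $\alpha_j$ be the one containing $\alpha$. Then $H(\alpha_j)\ge\log n_j-\kappa$. Let $s$ be the midpoint of $\Delta$, and let $p_\Delta$ be the probability, given $x_0$, that $d_sy(x)\in\mathcal E_j$. Fix a point $z_*$ in each cell. Since $\|d_sv\|\le e^{-5kR_j}\|v\|_\Delta$, we have for the point $z_*$ of $\zeta_\Delta$ that
\[
\dist\big(u(\alpha')d_sz_*,\,d_sy(x)\big)\le e^{-4kR_j}\qquad\text{for all }\alpha'\in\alpha_j .
\]
So, given $\zeta_\Delta$ and the event $d_sy(x)\in\mathcal E_j$, condition \eqref{rootthin} leaves at most $n_je^{-cR_j}$ possibilities for $\alpha_j$. Thus $H(\alpha_j\mid\zeta_\Delta)\le1+\log n_j-cR_jp_\Delta$. It follows that
\begin{align*}
cR_jp_\Delta-\kappa-1&\le H(\alpha_j)-H(\alpha_j\mid\zeta_\Delta)=H(\zeta_\Delta)-H(\zeta_\Delta\mid\alpha_j)\\
&\le H(\alpha_{j-1})+\sum_{\Delta'}H(\zeta_{\Delta'}\mid\alpha_{j-1})-H(\zeta_\Delta\mid\alpha_j)+O(1),
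\end{align*}
where the last step uses \eqref{glue}.

Put $e_j=R_J^{-1}\sum_\Delta H(\zeta_\Delta\mid\alpha_j)$, the sum being over the intervals of level $j$. We sum the last inequality over these intervals and divide by $R_J$. Since $H(\alpha_{j-1})\ll R_j/J$, the average $p_j(x_0)$ of the numbers $p_\Delta$ satisfies
\[
c\,p_j(x_0)\le e_{j-1}-e_j+O(1/J)+\kappa/R_0 .
\]
Now $e_J\ge0$, and $e_0=O(1)$ by the bound on the number of cells. Therefore $c\sum_jp_j(x_0)\le O(1)+J\kappa/R_0$.

Finally we average over $x_0$, whose density is $e^{-\kappa}/m_X(\mathcal X)$. The mean of $e^\kappa$ is at most $1/m_X(\mathcal X)$. By Jensen's inequality the mean of $\kappa$ is at most $(k+1)\log T$, and this is less than $R_0/J$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLattice}]
Let $J\ge40k^2$ be a large constant, and let $T$ be large in terms of $J$. Let $X_T$ be the compact set of $x$ with $\lambda_1(a_\bt x)\ge T^{-2}$ for all $\|\bt\|\le T$. Applying Siegel's bound at $O(T^{k-1})$ points $\bt$ gives $m_X(X\setminus X_T)\ll T^{-k-1}$.

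Let $I\subset[-1,1]$ be an open interval of length $3R_0^{2-k}$. Let $\mathcal X_I$ be the set of $x\in X_T$ that have a translate containing no $v\in\mathcal Q(T)$ with $\Nm(v)\in I$. We claim that
\begin{equation}\label{goal}
m_X(\mathcal X_I)<T^{-k-1}.
\end{equation}
The closures of $O(T^{k-2})$ such intervals cover $[-1,1]$. So \eqref{goal} implies the theorem, with $C=3J^{(J+1)(k-2)}$.

Suppose that \eqref{goal} fails. The translates in question form a compact set, so we may choose one, $y(x)$, as a Borel function of $x\in\mathcal X_I$. Put
\[
\mathcal Y=\{a_\bt y(x)\mid x\in\mathcal X_I,\ \|\bt\|\le T/2\}.
\]
Fix $1\le j\le J$ and write $R=R_j$. Let $I'$ be the interval of length $R^{2-k}$ with the same center as $I$. A displacement of size $e^{-3kR}$ in $Y$ moves the points of $\mathcal Q(R)$, and their values of $\Nm$, by $O(e^{-2kR})$. For $\|\bt\|\le R$, it changes $\lambda_1(a_\bt\,\cdot)$ by a factor of at most $2$. So the $e^{-3kR}$-neighborhood of $\mathcal Y$ lies in $\mathcal S(R,I')$.

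We now pass from $U$ to single root subgroups. List these as $u^{(1)},\dots,u^{(\nu)}$, in order of increasing distance from the diagonal. Define
\[
\Psi_0(y)=\max\big(0,1-e^{3kR}\dist(y,\mathcal Y)\big),\qquad\Psi_l(y)=\int_{-1}^1\Psi_{l-1}(u^{(l)}(\alpha)y)\,d\alpha .
\]
These functions have Lipschitz constants $O(e^{3kR})$. The product map $\RR^\nu\to U$ sends Lebesgue measure to Haar measure. So Proposition~\ref{propThin} gives $c=c(k)\in(0,1)$ such that $\Psi_\nu\le\theta^\nu$ everywhere, where $\theta=e^{-cR/\nu}$. As $\Psi_0=1$ on $\mathcal Y$, the sets
\[
\mathcal E_{j,l}=\{\Psi_{l-1}\ge\theta^{l-1},\ \Psi_l\le\theta^l\},\qquad1\le l\le\nu,
\]
cover $\mathcal Y$. On the $e^{-4kR}$-neighborhood of $\mathcal E_{j,l}$ we have $\Psi_{l-1}\ge\theta^{l-1}/2$ and $\Psi_l\le2\theta^l$. Evaluating $\Psi_l$ at one of its points shows that this neighborhood meets each segment $u^{(l)}([0,1])y'$ in measure at most $4\theta$. Thus $\mathcal E_{j,l}$ satisfies \eqref{rootthin} for $u^{(l)}$, with the constant $c/(2\nu)$.

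Choose $x\in\mathcal X_I$ and $\|\bt\|\le T/4$ uniformly and independently. Let $P_{j,l}$ be the probability that $a_\bt y(x)\in\mathcal E_{j,l}$. Then $\sum_lP_{j,l}\ge1$ for each $j$. For fixed $l$ and $\bt$, apply Lemma~\ref{lemEntropy} to the set $a_\bt\mathcal X_I$ and the section $a_\bt x\mapsto a_\bt y(x)$, and then average over $\bt$. Multiplication by $d_s$ with $0\le s\le R_J$ shifts $\bt$ by at most $10k^2T/J$. So it changes each of the averaged probabilities by $O(1/J)$. We obtain $\sum_jP_{j,l}\le C_1+O(1)$, and hence
\[
J\le\sum_{j,l}P_{j,l}\le\nu\,(C_1+O(1)).
\]
The right side depends only on $k$. For large $J$ this is a contradiction, which proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem~\ref{thmMain}}\label{secMain}

Let $C$ be as in Theorem~\ref{thmLattice}, and let $T$ be a large integer. The lattices in $\mathcal G(T,C)$ have covering radius at most $e^T$, so $\mathcal G(T,C)$ is relatively compact. If $\|g-1\|\le e^{-3kT}$, then $g\,\mathcal G(T,C)\subset\mathcal G(T+1,2C)$. We convolve the indicator function of $\mathcal G(T,C)$ with a smooth probability density supported on such $g$. This gives $f\in C_c^\infty(X)$ with
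\[
0\le f\le1_{\mathcal G(T+1,2C)},\qquad\int f\,dm_X\ge1-T^{-2},\qquad\|f\|_{C^r}\le e^{O(T)}.
\]
Fix $K\ge10k$ so large that the error in \eqref{equi} at $\tau=KT$ is at most $T^{-2}$ for large $T$. By the Borel--Cantelli lemma, $\mu$-almost every $A$ satisfies $g_{KT}\Lambda_A\in\mathcal G(T+1,2C)$ for all large $T$.

For such $A$ and $T$, and any $\bb$, we apply the definition of $\mathcal G$ with $\xi=0$ to the translate $g_{KT}(\Lambda_A-(\bb,0))$. We obtain integer vectors $\bp$ and $\bq$ with
\[
e^{(K/n-2)T}\le q_j\le e^{(K/n+2)T},\qquad\prod_jq_j\prod_i|(A\bq+\bp-\bb)_i|\le2CT^{2-k}.
\]
Given a large $Q$, take $T=\lfloor\log Q/(K/n+2)\rfloor$. Since $K/n\ge10$, we have $\sqrt Q\le q_j\le Q$, and the theorem follows. \qed

\section{Proof of Theorem~\ref{thmSharp}}\label{secSharp}

For nonzero $\xi\in\ZZ^m$ and $0<\eta<1/2$, the set of $A\in[0,1]^{mn}$ with $\prod_j\|(A^\top\xi)_j\|_\ZZ\le\eta$ has measure $O(\eta\log^{n-1}(1/\eta))$. The sum of $1/\Pi_+(\xi)$ over $2^l\le\|\xi\|<2^{l+1}$ is $O(l^{m-1})$. So by the Borel--Cantelli lemma, almost every $A$ satisfies
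\begin{equation}\label{dioph}
\Pi_+(\xi)\prod_{j=1}^n\|(A^\top\xi)_j\|_\ZZ\gg_A\big(\log(2+\|\xi\|)\big)^{-k}\qquad(\xi\in\ZZ^m\setminus\{0\}).
\end{equation}
We prove the theorem for every such $A$.

\subsection{Counting points in a box}
Let $\ell$ be large. Let $Q_j\ge1$ and $2^{-\ell}\le\delta_i\le1$ satisfy $\prod Q_j\prod\delta_i\ge\ell^{k+1}$. We claim that for every $\bb$,
\begin{equation}\label{count}
\#\{(\bp,\bq)\mid|q_j|\le Q_j,\ |(A\bq+\bp-\bb)_i|\le\delta_i\text{ for all }i,j\}\ll\prod Q_j\prod\delta_i .
\end{equation}
Majorize the indicator of $[-1,1]$ by a nonnegative Schwartz function whose Fourier transform is supported in $(-\frac12,\frac12)$. Use it in each coordinate, and apply Poisson summation on $\Lambda_A$. A nonzero dual vector can contribute only if some nonzero $\xi\in\ZZ^m$ has $|\xi_i|\le1/\delta_i$ and $\|(A^\top\xi)_j\|_\ZZ\le1/Q_j$ for all $i$ and $j$. This is excluded by \eqref{dioph}, and \eqref{count} follows.

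\subsection{The boxes to be avoided}
Let $\kappa>0$ be a small constant. Put $\epsilon_\ell=\kappa\,\ell^{2-k}/\log\ell$ for $\ell\ge2$, and $\epsilon_0=\epsilon_1=\epsilon_2$. A \textit{shape} is a tuple of powers of two $Q_1,\dots,Q_n\ge1$ and $\delta_1,\dots,\delta_m\le1$. Its \textit{level} $\ell$ is given by $\min\delta_i=2^{-\ell}$, and its \textit{volume} is $\prod Q_j\prod\delta_i$. We call it \textit{critical} if its volume lies in $(\epsilon_\ell/2,\epsilon_\ell]$. There are $O(\ell^{k-2})$ critical shapes of level $\ell$. The \textit{boxes} of a shape are the sets $A\bq+\bp+\prod_i[-\delta_i,\delta_i]$ with $|q_j|\le Q_j$.

Suppose that $\bb$ lies in no box of a critical shape of level at least $\ell_0$, for some $\ell_0$. We check that $\bb$ then belongs to the set in the theorem. Given a large $\bq$, let $Q_j$ be the least power of two that is at least $\max(1,|q_j|)$. Start with all $\delta_i=1$, and halve one $\delta_i$ at a time, always keeping $\delta_i\ge\|(A\bq-\bb)_i\|_\ZZ$.

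If the volume ever became at most $\epsilon_\ell$, then at the first such moment the shape would be critical. Its level would be at least $\ell_0$, because $2^{m\ell}\ge\|\bq\|$. This contradicts our assumption. So the volume stays above $\epsilon_\ell$, which forces $\ell\ll\log\|\bq\|$. The process therefore stops, and then $\|(A\bq-\bb)_i\|_\ZZ>\delta_i/2$ for all $i$. Hence $\Pi(A,\bb,\bq)\ge2^{-k}\epsilon_\ell$, as required.

\subsection{Avoiding the boxes}
Let $\ell$ be large, put $w=\lceil3k\log_2\ell\rceil$, and let $D$ be a closed dyadic cube of side $2^{w-\ell}$. For a critical shape of level $\ell$, put $\delta_i'=\max(\delta_i,2^{w-\ell})$. Then $\prod Q_j\prod\delta_i'\ge2^w\epsilon_\ell/2\ge\ell^{k+1}$. By \eqref{count}, the cube $D$ meets $O(\prod Q_j\prod\delta_i')$ boxes of this shape. Each of them meets a proportion $O(\prod\delta_i/\delta_i')$ of the dyadic subcubes of $D$ of side $2^{-\ell}$. So all critical shapes of level $\ell$ together meet at most a proportion $C_2\kappa/\log\ell$ of these subcubes, where $C_2=C_2(k)$.

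Let $0<s<m$, and let $\ell_0$ be large. Let $O_1,O_2,\dots$ be any sets with diameters in $(0,2^{-\ell_0}]$ and with $\sum(\operatorname{diam}O_i)^s\le1$. Put $K_\ell=[0,1]^m$ for $\ell<\ell_0$. For $\ell\ge\ell_0$, let $K_\ell$ be the union of the closed dyadic cubes of side $2^{-\ell}$ in $K_{\ell-1}$ that meet neither a box of a critical shape of level $\ell$, nor a set $O_i$ with diameter in $(2^{-\ell-1},2^{-\ell}]$. With $\eta_\ell=3C_2\kappa/\log\ell$, we have
\[
|K_{\ell-1}|-|K_\ell|\le\tfrac13\eta_\ell|K_{\ell-w}|+O(2^{-(m-s)\ell}).
\]

We show by induction that $|K_\ell|\ge(1-\eta_\ell)|K_{\ell-1}|$. If $\kappa$ is small, then $\sum_{\ell-w<j<\ell}\eta_j\le1/2$, so the inductive hypothesis gives $|K_{\ell-w}|\le2|K_{\ell-1}|$. It also gives $|K_{\ell-1}|\ge e^{-O(\ell/\log\ell)}$. So the last term above is at most $\frac13\eta_\ell|K_{\ell-1}|$ when $\ell_0$ is large. This completes the induction.

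The compact sets $K_\ell$ therefore have a common point. It belongs to the set in the theorem and lies in no $O_i$. Hence that set has positive $s$-dimensional Hausdorff measure for every $s<m$. \qed

\section{Conclusion}

For a typical matrix, multiplicatively badly approximable shifts appear exactly when the exponent of the logarithm passes $m+n-2$. We have not decided whether $\Mad_A^{m+n-2}(m,n)$ itself is nonempty for almost every $A$. This amounts to removing the factor $\log\log$ from Theorem~\ref{thmSharp}. The count after Theorem~\ref{thmLattice} suggests that it can be removed, in which case Theorem~\ref{thmMain} is optimal up to the constant $C$.

Some matrices must be excluded from Theorem~\ref{thmMain}, as $A=0$ shows. It would be interesting to know the Hausdorff dimension of the exceptional set, and whether the pairs of cubic irrationals treated in \cite{Sh} and \cite{GV} belong to it.

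\begin{thebibliography}{BHKV}

\bibitem[Ba]{Ba} D.~Badziahin, \textit{On multiplicatively badly approximable numbers}, Mathematika \textbf{59} (2013).

\bibitem[BHZ]{BHZ} T.~B\'enard, W.~He and H.~Zhang, \textit{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\RR^d$}, preprint (2025).

\bibitem[BHKV]{BHKV} Y.~Bugeaud, S.~Harrap, S.~Kristensen and S.~Velani, \textit{On shrinking targets for $\ZZ^m$ actions on tori}, Mathematika \textbf{56} (2010).

\bibitem[BM]{BM} Y.~Bugeaud and N.~Moshchevitin, \textit{Badly approximable numbers and Littlewood-type problems}, Math. Proc. Cambridge Philos. Soc. \textbf{150} (2011).

\bibitem[CT]{CT} S.~Chow and N.~Technau, \textit{Dispersion and Littlewood's conjecture}, Adv. Math. \textbf{447} (2024).

\bibitem[EK]{EK} M.~Einsiedler and A.~Katok, \textit{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. \textbf{56} (2003).

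\bibitem[ET]{ET} M.~Einsiedler and J.~Tseng, \textit{Badly approximable systems of affine forms, fractals, and Schmidt games}, J. Reine Angew. Math. \textbf{660} (2011).

\bibitem[GV]{GV} A.~Gorodnik and P.~Vishe, \textit{Diophantine approximation for products of linear maps---logarithmic improvements}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[HJK]{HJK} A.~Haynes, J.~L.~Jensen and S.~Kristensen, \textit{Metrical musings on Littlewood and friends}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[Ka]{Ka} R.~Kaufman, \textit{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968).

\bibitem[KKL]{KKL} T.~Kim, W.~Kim and S.~Lim, \textit{Dimension estimates for badly approximable affine forms}, arXiv:2111.15410.

\bibitem[KM]{KM} D.~Kleinbock and G.~A.~Margulis, \textit{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, in: Number theory, analysis and geometry, Springer, 2012.

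\bibitem[PS]{PS} Y.~Peres and W.~Schlag, \textit{Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. \textbf{42} (2010).

\bibitem[Sc]{Sc} W.~M.~Schmidt, \textit{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. \textbf{110} (1964).

\bibitem[Sh]{Sh} U.~Shapira, \textit{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. \textbf{173} (2011).

\bibitem[Ta]{Ta} T.~Tao, \textit{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\end{thebibliography}

\end{document}
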